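# Saturation for $E_8$ with one regular weight

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

In this paper we prove a saturation theorem for tensor products of representations of $E_8$, and of the other simply laced groups. Let $\lambda_1,\lambda_2,\lambda_3$ be dominant weights whose sum lies in the root lattice, and assume that one of them is regular. We show (Theorem 6.1) that if

$$\bigl(V(N\lambda_1)\otimes V(N\lambda_2)\otimes V(N\lambda_3)\bigr)^{\mathfrak g}\neq0 \tag{1.1}$$

for some $N\ge1$, then (1.1) holds for every $N\ge2$. The other two weights are arbitrary.

Kapovich and Millson [KM1] conjectured that (1.1) then holds for $N=1$, with no regularity assumption. We fall short of their conjecture in both respects. It is known in type $A$ [KT], in type $D_4$ [KKM] and in types $D_5,D_6$ [Ki], and the recent preprint [OA] proves it for all $D_n$. For $E_6,E_7,E_8$ the general theorem of [KM2] gives (1.1) when $N$ is divisible by $36$, $144$, $3600$ respectively. Thus, for triples with a regular member, we replace $3600$ by any integer greater than one.

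The proof is organized by the finite stabilizers of semistable triples of flags. In section 2 we detect invariants by one explicit functional, which lets us pass from a root subsystem to the whole root system. Related explicit invariants occur in type $A$ in [DW], and related transfer results in [MPR]. In section 3 we reduce to cyclic stabilizers; their role in the saturation problem was pointed out in [KT, §7]. In section 4 we lift sections from orbifold curves in the quotient, which handles the orders $2,3,4$. These curves play the part of the one-parameter deformations of paths in [OA]. The orders $5$ and $6$ occur only for $E_8$, and we treat them in section 5 by a different method. We work over $\mathbb C$.

## 2. The Three-Point Function

Let $R$ be a simply laced root system, with roots of squared length $2$, root lattice $Q$ and weight lattice $P$. Let $\mathfrak g\supset\mathfrak t$ be its Lie algebra and Cartan subalgebra. We identify both with their duals. For any $\lambda\in P$, let $V(\lambda)$ be the irreducible module with extremal weight $\lambda$.

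A *subsystem* is a set $R'=R\cap Q'$, where $Q'$ is a lattice generated by roots. Weights of $R$ restrict to weights of $R'$, and regular weights stay regular. We call a triple $x=(\lambda_1,\lambda_2,\lambda_3)\in P^3$

- *admissible* for $R'$ if $\sum\lambda_i\in Q'$;
- *feasible* for $R'$ if $\sum\lambda_i\in\mathbb QR'$ and (1.1) holds for the Lie algebra of $R'$ and some $N\geq 1$;
- *realized* for $R'$ if it is admissible and this holds with $N=1$.

When $R'=R$ we omit it. By multiplying sections of line bundles, a sum of realized dominant triples is realized.

The level one integrable $\hat{\mathfrak g}$-modules are the lattice modules $\mathcal V_{\lambda+Q}$ of [FK]. They contain extremal vectors $e^\lambda$. Writing $X(n)=X\otimes z^n$, we have, for a root vector $e_\gamma$,

$$e_\gamma(n)e^\lambda=0\ \text{ for } n\ge-(\gamma,\lambda),\qquad e_\gamma(-(\gamma,\lambda)-1)e^\lambda=\pm e^{\lambda+\gamma}. \tag{2.1}$$

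We identify $V(\lambda)$ with $U(\mathfrak g)e^\lambda$.

Let $x$ be admissible. Attach the modules $\mathcal V_{\lambda_i+Q}$ to the points $1,0,\infty$ of $\mathbb P^1$, and let $\mathcal A$ be the ring of rational functions regular elsewhere. Up to a scalar there is a unique nonzero $\mathfrak g\otimes\mathcal A$-invariant functional $\Omega$ on the tensor product of these modules. It is given by vertex operators, and it is nonzero on $e^{\mu_1}\otimes e^{\mu_2}\otimes e^{\mu_3}$ whenever $\sum\mu_i=0$; see [DL].

**Proposition 2.2.** *An admissible triple is realized if and only if $\Omega$ is nonzero on $V(\lambda_1)\otimes V(\lambda_2)\otimes V(\lambda_3)$.*

*Proof.* As $\Omega$ is $\mathfrak g$-invariant, one implication is clear. For the other, take $\lambda=\lambda_1$, $\mu=\lambda_2$ and $\nu=-\lambda_3$ dominant, and put $\beta=\lambda+\mu-\nu$. Let $\mathbf i=(i_1,\dots,i_k)$ be a word in the simple roots with sum $\beta$. The vertex operator formula shows that $\Omega(e^\lambda\otimes f_{i_k}\cdots f_{i_1}e^\mu\otimes e^{-\nu})$ is a nonzero multiple of

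$$I(\mathbf i)=\operatorname{Res}\ \prod_{a<b}(t_b-t_a)^{(\alpha_{i_a},\alpha_{i_b})}\prod_a t_a^{-(\mu,\alpha_{i_a})}(1-t_a)^{-(\lambda,\alpha_{i_a})}\,dt_a . \tag{2.3}$$

Here the integrand is expanded in the region $|t_1|\ll\dots\ll|t_k|\ll1$. We must find a word with $I(\mathbf i)\ne0$.

Consider Nakajima's quiver variety $\mathfrak M(\beta)$ with framing $W_i$ of dimension $(\mu,\alpha_i)$ and tautological bundles $V_i$. Its Lagrangian core $\mathfrak L(\beta)$ parametrizes the submodules of dimension $\beta$ of an injective module $J$ over the preprojective algebra [ST]. We use two known facts.

a) The space $\bigoplus_\beta H_{\rm top}(\mathfrak L(\beta))$ is the irreducible module $V(\mu)$, with $f_i$ acting, up to sign, by the Hecke correspondence [Na]. So $H_{\rm top}(\mathfrak L(\beta))$ is spanned by the classes $c_{\mathbf i}=f_{i_k}\cdots f_{i_1}[\mathrm{pt}]$.

b) The irreducible components of the $\mathfrak L(\beta)$ form the crystal of $V(\mu)$ [Sa]. Here $\varepsilon_i(Z)$ is the multiplicity of the $i$-th simple module in the top of a general module in $Z$.

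The Hecke correspondence is smooth. It lies in the bundle of lines $\ell\subset(W_i\oplus\bigoplus_{j\sim i}V_j)/V_i$, where it is the zero scheme, of the expected dimension, of the natural section of $\operatorname{Hom}(\ell,V_i)$. Let $F$ be a polynomial in the Chern classes of the $V_j$. The push-forward formula for a projective bundle gives

$$\int_{f_ic}F=\pm\int_c\operatorname{Res}_{t=\infty}\ F^{+t}\ t^{-(\mu,\alpha_i)}\prod_j\prod_v(t-v)^{(\alpha_i,\alpha_j)}\,dt .$$

Here $v$ runs over the Chern roots of $V_j$, and $F^{+t}$ means that $t$ is adjoined to the Chern roots of $V_i$. Put $\mathcal N=\bigoplus_i V_i^{\oplus(\lambda,\alpha_i)}$. Iterating the formula, we find $I(\mathbf i)=\pm\int_{c_{\mathbf i}}c(\mathcal N^*)^{-1}$.

Now suppose that $x$ is realized. By b) and the tensor product rule for crystals, $\mathfrak L(\beta)$ has a component $Z$ with $\varepsilon_i(Z)\le(\lambda,\alpha_i)$ for all $i$. Let $\Pi$ be the projective module whose top has multiplicities $(\lambda,\alpha_i)$. The fiber of $\mathcal N$ at a module $M\subset J$ is $\operatorname{Hom}(\Pi,M)\subset\operatorname{Hom}(\Pi,J)$.

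For general $M\in Z$, a general map $\Pi\to M$ is onto, and so determines $M$. Hence the projectivization of $\mathcal N|_Z$ maps birationally onto its image in $\mathbb P\operatorname{Hom}(\Pi,J)$. Up to sign, $\int_Zc(\mathcal N^*)^{-1}$ is the degree of this image, so it is nonzero. By a), some $I(\mathbf i)$ is nonzero. ∎

**Corollary 2.4.** *A triple which is realized for a subsystem $R'$ is realized for $R$.*

*Proof.* Let $\mathfrak g'$ be the semisimple subalgebra with roots $R'$. The vectors $e^{\lambda_i}$ generate level one $\hat{\mathfrak g}'$-modules. The restriction of $\Omega$ to them is invariant, and it is nonzero because $\sum\lambda_i\in Q'$. It is therefore the three-point function of $\mathfrak g'$. Apply Proposition 2.2 to $\mathfrak g'$ and then to $\mathfrak g$. ∎

## 3. The Stabilizers

In sections 3–5 the root system $R$ is irreducible of rank $r$, and $G\supset T$ is the adjoint group. The triple $x$ is dominant, admissible and feasible, and **$\lambda_3$ is regular**.

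The triple defines an ample $G$-linearized line bundle $L$ on

$$X=G/P_1\times G/P_2\times G/B .$$

The semistable locus $X^{ss}$ is nonempty. Invariant sections of $L^N$ on $X^{ss}$ extend to $X$ (see [Te]), so $Nx$ is realized if and only if $H^0(X^{ss},L^N)^G\neq0$. By a *conjugate* of $x$ we mean a triple $(w_i\lambda_i)$ with $w_i$ in the Weyl group.

Let $S\subset T$ be a subgroup, with connected centralizer $H$. The components of $X^S$ are products of three flag varieties of $H$, and each corresponds to a conjugate of $x$. A point of $X^S$ is semistable for $G$ if and only if it is semistable for $H$. If a component contains such a point, the corresponding conjugate is feasible for the roots of $H$. For $s\in T$ we write $R_s$ for the set of roots trivial on $s$, and $Q_s$ for the lattice they generate.

**Lemma 3.1.** *Suppose that no conjugate of $x$ is both admissible and feasible for a proper subsystem. Then every semistable point is stable. Its stabilizer is cyclic, conjugate to $\langle s\rangle\subset T$. If $s\ne1$, then:*

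a) *$R_s$ is obtained by deleting a node from the extended Dynkin diagram, and the order of $s$ is the coefficient of the highest root at that node;*

b) *some conjugate of $x$ is feasible for $R_s$, and its sum generates $Q/Q_s$.*

*Proof.* If some semistable point is not stable, then a one-parameter subgroup fixes a semistable point. So a conjugate of $x$ is feasible for a proper Levi subsystem $R'$. It is also admissible, since $Q\cap\mathbb QR'=Q'$. This is excluded.

Thus every stabilizer $S$ is finite. It lies in a Borel subgroup, so we may assume that $S\subset T$. For $1\ne s\in S$, the center of the connected centralizer of $s$ fixes the point, and so is finite. The theorem of Borel and de Siebenthal gives a), and shows that $Q_s$ consists of the elements of $Q$ trivial on $s$. By hypothesis $\sum w_i\lambda_i\notin Q_s$. Hence $\sum w_i\lambda_i$ is a faithful character of $S$, and the lemma follows. ∎

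**Lemma 3.2.** *Let $y\in X$ be stable, and let $t\in G$ be an element of order $p\in\{2,3\}$ fixing $y$. Then $t$ acts nontrivially on $T_yX/\mathfrak g$.*

*Proof.* Take $t\in T$, with connected centralizer $H$. As above, $H$ is semisimple. Replace $x$ by the conjugate corresponding to $y$. Let $\Phi_i$ be the set of roots orthogonal to $\lambda_i$, and let $d_i$ be the dimension of the centralizer of $\lambda_i$ in $H$. Put

$$D=|R\setminus R_t|,\qquad z_i=|\Phi_i\setminus R_t|.$$

Since $\Phi_3$ is empty, the non-invariant part of $T_yX/\mathfrak g$ has dimension $\frac12(D-z_1-z_2)$. We must show that $z_1+z_2<D$.

The stabilizer of $y$ is finite, so counting dimensions gives

$$|\Phi_1|+|\Phi_2|\le|R|-2r,\qquad d_1+d_2\le\dim H-r. \tag{3.3}$$

The second inequality also holds for each normal factor of $H$. In particular, $\lambda_1$ and $\lambda_2$ are nonzero on every simple factor of $H$.

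Type $A$ does not occur. In type $D$ we have $p=2$, and $H$ is isogenous to $SO(U)\times SO(U')$, with $\dim U=u$ and $\dim U'=u'$ even. Let $m_i$ and $m_i'$ be the vectors of eigenvalue multiplicities of $\lambda_i$ on $U$ and $U'$. For $SO(U)$, inequality (3.3) reads

$$\sum_{i=1,2}\bigl(|m_i|^2-m_i(0)\bigr)\le u^2-2u .$$

As $m_i(0)\le u-2$, we get $\sum|m_i|^2<u^2$, and similarly for $U'$. By the Cauchy–Schwarz inequality, $z_1+z_2=\sum\langle m_i,m_i'\rangle<uu'=D$.

In type $E$ we use the following consequence of [Vi]. If a semisimple Lie algebra of rank $k$ is graded by $\mathbb Z/p$, then the dimension of each graded piece exceeds that of the degree zero piece by at most $k/(p-1)$. Applied to $\Phi_i$, whose rank is less than $r$, this gives

$$z_i\le(p-1)(d_i-1)+r-1,\qquad z_i\le(1-\tfrac1p)|\Phi_i|+\operatorname{rank}\Phi_i. \tag{3.4}$$

The first bound and (3.3) give $z_1+z_2\le(p-1)(\dim H-r-2)+2r-2$. This settles five cases:

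| $R\supset R_t$ | $E_7\supset A_7$ | $E_8\supset D_8$ | $E_6\supset3A_2$ | $E_7\supset A_5A_2$ | $E_8\supset A_8$ |
|---|---|---|---|---|---|
| bound | 66 | 124 | 42 | 80 | 154 |
| $D$ | 70 | 128 | 54 | 90 | 168 |

In the four remaining cases $H$ has two simple factors, so $\Phi_i\cap R_t$ has rank at most $r-2$. Hence, if $p=2$ and $\Phi_i$ is irreducible of rank $r-1$, the involution $t$ is of Hermitian type on $\Phi_i$. For all other $\Phi_i$ we use the second bound in (3.4).

- $E_6\supset A_5A_1$, $D=40$. Here $z_i\le20$, with equality only for $\Phi_i=D_5$. By (3.3), $\Phi_1$ and $\Phi_2$ are not both $D_5$.
- $E_7\supset D_6A_1$, $D=64$. Here $z_i\le32$, with equality only for $\Phi_i=E_6$. By (3.3), they are not both $E_6$.
- $E_8\supset E_7A_1$, $D=112$. Here $z_i\le54$.
- $E_8\supset E_6A_2$, $D=162$. Here $z_i\le91$ if $\Phi_i=E_7$, and $z_i\le63$ otherwise. By (3.3), they are not both $E_7$.

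In each case $z_1+z_2<D$. ∎

## 4. The Curves

This section is devoted to the following statement.

**Proposition 4.1.** *Let $m\in\{2,3,4\}$. Suppose that every semistable point is stable, with cyclic stabilizer of order dividing $m$. Then $(m-1)x$ is realized.*

We keep these hypotheses throughout the section. By Lemma 3.2 and the slice theorem, $G$ acts generically freely on $X$.

Let $\mathcal B$ be the flag variety, and let $\widetilde X\subset\mathcal B^3$ be the preimage of $X^{ss}$. Write $\pi:\widetilde X\to X^{ss}$ for the projection. We stratify $\widetilde X$ by the relative positions of the three pairs $(B_1,B_2)$, $(B_2,B_3)$, $(B_3,B_1)$, which we call the *sides*.

These three stratifications are transversal. Indeed, consider the map

$$\bigoplus_i\mathfrak g/\mathfrak b_i\longrightarrow\bigoplus_i\mathfrak g/(\mathfrak b_i+\mathfrak b_{i+1}).$$

A linear form vanishing on its image is given by a single element of $\mathfrak b_1\cap\mathfrak b_2\cap\mathfrak b_3$, and this intersection is zero at a stable point.

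Let $O\subset\mathcal B^2$ be a $G$-orbit closure, with reduced boundary $\partial O$. Then $O$ is normal and $\omega_O(\partial O)\cong L_{-\rho}\boxtimes L_{-\rho}$. The union of the Schubert divisors in $\mathcal B$ is log canonical. For these facts see [BK] and [KS]. By transversality and adjunction, every irreducible component $C$ of the closure of a stratum is normal, and

$$K_C+\partial C\sim0\quad\text{$G$-equivariantly.} \tag{4.2}$$

Moreover, the pair $(\widetilde X,\Delta)$ with $\Delta=\partial\widetilde X$ is log canonical. Each proper $C$ is a log canonical center, because it is obtained from the components of $\Delta$ by repeatedly taking components of intersections [Am].

**Lemma 4.3.** *Let $C$ be as above. Let $f$ be a nonzero invariant section of $L^N$ over $\pi(C)$ which is continuous and whose pull-back to $C$ is regular. Then $Nx$ is realized.*

*Proof.* If $\pi(C)=X^{ss}$, then $f$ is regular by normality. Otherwise we use the standard tie-breaking argument. Choose an invariant section $h$ of some $L^k$ which vanishes on $\pi(C)$, but on no log canonical center whose image is not contained in $\pi(C)$. Let $\sigma:\widehat X\to\widetilde X$ be an equivariant log resolution of $\Delta+\operatorname{div}h$.

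The divisor $\Delta$ has class $(2\rho,2\rho,2\rho)$, so it is $\pi$-ample. For $0<\epsilon\ll\delta\ll1$, the divisor

$$M=\sigma^*(NL+\epsilon\Delta-\delta\operatorname{div}h)$$

is therefore nef and big on the projective quotient $\widehat X/G$.

As $K_{\widetilde X}+\Delta\sim0$, the coefficient of a prime divisor $F$ in $K_{\widehat X}+\lceil M\rceil-N\sigma^*L$ is

$$\lceil a_F-1+\epsilon\operatorname{ord}_F\Delta-\delta\operatorname{ord}_Fh\rceil ,$$

where the integer $a_F\ge0$ is the log discrepancy of $F$. Thus $K_{\widehat X}+\lceil M\rceil\sim N\sigma^*L+A-E$. Here $A$ is effective and exceptional, and $E$ is the reduced sum of the divisors with $a_F=0$ which map into $\pi(C)$.

On $\widehat X/G$, the invariant sections of this bundle are the sections of a Weil divisor numerically equivalent to $K+\Theta+M$, where $\Theta$ is a klt boundary. Kawamata–Viehweg vanishing shows that invariant sections of $N\sigma^*L+A$ extend from $E$ to $\widehat X$.

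The pull-back of $f$ to each component of $E$ is continuous and rational, hence regular. These pull-backs agree on intersections, so they give a section on the normal crossing divisor $E$. It is nonzero, because some component of $E$ dominates $C$. It extends to $\widehat X$, and it descends to $X^{ss}$ because $A$ is exceptional. ∎

Call a point of $\widetilde X$ *minimal* if the sum of the lengths of its three relative positions is as small as possible.

Let $P$ be a parabolic subgroup and $B'$ a Borel subgroup. Write $\operatorname{pr}_PB'$ for the Borel subgroup of $P$ nearest to $B'$. Every $B''\subset P$ is joined to $B'$ by a minimal gallery through $\operatorname{pr}_PB'$. So a minimal point stays minimal if $B_1$ or $B_2$ is replaced by the projection of one of the other two flags.

Consequently, the image $y=(P_1,P_2,B_3)$ of a minimal point has the following three minimal lifts:

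$$\begin{array}{lll}
B_1=\operatorname{pr}_{P_1}B_3, & B_2=\operatorname{pr}_{P_2}B_3, & \text{free side }(B_1,B_2);\\
B_1=\operatorname{pr}_{P_1}B_3, & B_2=\operatorname{pr}_{P_2}B_1, & \text{free side }(B_2,B_3);\\
B_2=\operatorname{pr}_{P_2}B_3, & B_1=\operatorname{pr}_{P_1}B_2, & \text{free side }(B_3,B_1).
\end{array}\tag{4.4}$$

In each line the two other sides are in positions which are minimal coset representatives. It is here that we need $B_3$ to be a full flag.

**Lemma 4.5.** *The stratum of a minimal point $\tilde y$ is a finite union of orbits. The points $\tilde y$ and $\pi(\tilde y)$ have the same stabilizer.*

*Proof.* Let $C$ be a component of the stratum. It is smooth, and by minimality it is closed in $\widetilde X$. By (4.2), the projective variety $C/G$ carries a nonzero orbifold form of top degree. As $C/G$ has quotient singularities, this form extends to a resolution.

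On the other hand, the intersection of two Bruhat cells for any two Borel subgroups is a finite union of pieces $\mathbb A^a\times\mathbb G_m^b$ [Cu]. So $C/G$ is unirational, and must be a point.

For the second claim, put $B_1^0=\operatorname{pr}_{P_1}B_3$. The point $(B_1^0,B_2,B_3)$ is minimal, so $B_2$ lies on a minimal gallery from $\operatorname{pr}_{P_2}B_1^0$ to $\operatorname{pr}_{P_2}B_3$. The stabilizer of $\pi(\tilde y)$ fixes both ends of this gallery, and hence fixes $B_2$. The same argument applies to $B_1$. ∎

*Proof of Proposition 4.1.* Put $N=m-1$. If the stabilizer of some minimal point acts trivially on $L^N$, apply Lemma 4.3 to its orbit. Assume from now on that this never happens. Let $y$ be the image of a minimal point, and let $t$ be an element of prime order in its stabilizer.

We first construct a curve through $y$. By Lemma 4.5, applied to the first lift in (4.4), the space $T_yX/\mathfrak g$ has a $t$-stable filtration with quotients

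$$\mathfrak g/(\mathfrak b_1+\mathfrak b_2),\qquad \mathfrak g/(\mathfrak b_3+\mathfrak p_2),\qquad\mathfrak g/(\mathfrak b_3+\mathfrak p_1).$$

These are quotients of the normal spaces $\mathfrak g/(\mathfrak b'+\mathfrak b'')$ of the three free sides $(B',B'')$. By Lemma 3.2, there is a lift $\tilde y$ in (4.4) such that $t$ acts nontrivially on the normal space of its free side.

Choose a maximal torus of $B'\cap B''$ containing $t$. Take $B'$ as the positive Borel subgroup, and let $u$ be the position of $B''$. The weights of the normal space are the negatives of the roots in $S=R^+\cap uR^+$. Choose $\gamma\in S$ of least height with $\gamma(t)\ne1$. Then $\gamma$ is not a sum of two elements of $S$. Now

$$\ell(s_\gamma u)-\ell(u)=1+2\,\#\{\{\alpha,\alpha'\}\subset S:\alpha+\alpha'=\gamma\},$$

so $s_\gamma u$ covers $u$.

Replace $u$ by $s_\gamma u$ on the free side, and keep the other two positions. Let $C$ be the component through $\tilde y$ of the closure of the resulting stratum. It is normal of dimension $\dim G+1$, so $\mathcal C=[C/G]$ is a smooth proper orbifold curve. Its boundary points are minimal.

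The element $t$ acts nontrivially on the tangent line of $\mathcal C$ at $\tilde y$. The stabilizer of $\tilde y$ is cyclic of prime power order, so it acts faithfully on this line. Hence the generic stabilizer of $\mathcal C$ is trivial.

By (4.2), $\mathcal C$ carries a nowhere vanishing logarithmic one-form with poles exactly at the boundary. Therefore $\mathcal C$ is rational, it has two boundary points, and it has no other orbifold points.

A point of $C\setminus\partial C$ is the only point of $C$ in its fiber of $\pi$, because its two non-free positions are minimal coset representatives. In particular $L$ has positive degree on $\mathcal C$. So the sections of $L^N$ on $\mathcal C$ are indexed by the integers in an interval $[Na,Nb]$, with $a<b$ in $\frac1m\mathbb Z$. Such an integer exists, since

$$\frac jm\le\frac j{m-1}\le\frac{j+1}m\qquad(0\le j\le m-1).$$

Let $f$ be a nonzero section. It vanishes on $\partial C$, where by assumption the stabilizers act nontrivially on $L^N$. So $f$ descends to a continuous section on $\pi(C)$, and Lemma 4.3 applies. ∎

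## 5. The Orders Five and Six

We now turn to the two stabilizers which are not covered by section 4. In this section $R=E_8$.

**Proposition 5.1.** *Suppose that some conjugate of $x$ is feasible for a subsystem $R'$, and that its sum generates $Q/Q'$.*

a) *If $R'=A_4A_4$, then $2x$ and $3x$ are realized.*

b) *If $R'=A_5A_2A_1$, then $2x$ is realized.*

The idea is to show that many triples $(\lambda_1,\lambda_2,\lambda_3-\gamma)$, with $\gamma$ a root, are realized, and then to add two or three of them.

We may assume that $x$ is not realized. We replace $x$ by the conjugate in question, and choose the positive roots so that $\lambda=\lambda_3$ is dominant.

For $X\in\mathfrak g$, let $\widetilde X=\operatorname{Ad}(z^{-\lambda})X$. For $g=(g_1,g_2,g_3)\in G^3$ define $\psi(g)\in\mathfrak g$ by

$$(\psi(g),X)=\Omega\bigl(g_1e^{\lambda_1}\otimes g_2e^{\lambda_2}\otimes g_3\,(z^{-1}\widetilde X)\,e^{\lambda}\bigr).$$

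Let $\Psi\subset\mathfrak g$ be the closure of the cone over the image of $\psi$. Let $\Gamma$ be the set of roots $\gamma$ such that the component $\psi_\gamma\in\mathfrak g_\gamma$ is not identically zero on $\Psi$.

By (2.1), the triple $(\lambda_1,\lambda_2,\lambda-\gamma)$ is realized for $\gamma\in\Gamma$. The weight $\lambda-\gamma$ is dominant. Indeed, as $\lambda$ is regular, the only other possibility is that $\gamma$ is simple with $(\lambda,\gamma)=1$, and then $x$ would be realized. Adding triples, we obtain:

$$\text{if $N$ elements of $\Gamma$ have sum zero, then $Nx$ is realized.}\tag{5.2}$$

For $a\in\mathfrak t$, let $K_a$ be the operator which is zero on $\mathfrak t$ and is the scalar $(a,\gamma)/(\lambda,\gamma)$ on $\mathfrak g_\gamma$. The vector fields in the next lemma are the Euler equations of Mishchenko and Fomenko [MF].

**Lemma 5.3.** *The vector fields $D_a\psi=[K_a\psi,\psi]$ are tangent to $\Psi$.*

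*Proof.* Since $\lambda$ is regular, (2.1) shows that $a(-1)e^\lambda$ is a highest weight vector of weight $\lambda$ for $\mathfrak g$. As $x$ is not realized, $\Psi$ is orthogonal to $\mathfrak t$.

Fix $g$, and put $\mathfrak l_i=\operatorname{Ad}(g_iz^{-\lambda_i})\,\mathfrak g[[z]]$, where $z$ is the local coordinate at the $i$-th point. This Lie algebra acts on $g_ie^{\lambda_i}$ by scalars. It is its own annihilator for the residue pairing. To ease notation, assume that $g_3=1$.

Suppose that $\xi\in\mathfrak g\otimes\mathcal A$ and $c_i\in\mathfrak g$ satisfy $c_i-\xi\in\mathfrak l_i$ for all three $i$. Write $c_3-\xi\equiv\widetilde Y$ modulo $z\mathfrak l_3$. Differentiate $\psi$ along the path $(\exp(\tau c_i)g_i)$. By the invariance of $\Omega$, we may replace $c_i$ by $c_i-\xi$ in this computation. The terms involving $\Omega(g_1e^{\lambda_1}\otimes g_2e^{\lambda_2}\otimes e^\lambda)$ vanish, and we find that the derivative lies in

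$$-[Y,\psi]+\mathbb C\psi .$$

It therefore suffices to produce such data with $Y=\pm K_a\psi$.

Put $u=[a,\psi]$. Because $\Psi\perp\mathfrak t$, every $Y$ as above satisfies $(Y,u)=0$. Consider the form $\omega=\widetilde u\,dz/z$ at the third point, extended by zero at the other two. It has no residue, since $u$ has no component in $\mathfrak t$.

Let $\mathcal M=\bigoplus_i(\mathfrak g+\mathfrak l_i)$. The equations $(Y,u)=0$ say that $\omega$ annihilates $\mathcal M\cap(\mathfrak g\otimes\mathcal A)$. By Serre duality, there is a $\mathfrak g$-valued form $\eta$, regular away from the three points, such that $\eta-\omega$ annihilates $\mathcal M$. That is, at the $i$-th point $\eta-\omega$ lies in $\mathfrak l_i\,dz$ and has no residue.

So $\eta$ has no residues, and $\eta=d\xi$ with $\xi\in\mathfrak g\otimes\mathcal A$. Integrate term by term. At the first two points $\xi\in\mathfrak g+z\mathfrak l_i$, and at the third $\xi\in\mathfrak g-\widetilde{K_a\psi}+z\mathfrak l_3$. This is the required $\xi$. ∎

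We next find a point of $\Psi$ from which to start. We need a lemma in type $A$, whose proof is the fixed point argument of [KLM]. Given a cyclic order on the weights of $\mathbb C^n$, a *cyclic interval* of length $k$ is a sum of $k$ consecutive weights.

**Lemma 5.4.** *Let $(\mu_1,\mu_2,\mu_3)$ be a feasible dominant triple for $\mathfrak{sl}_n$. Suppose that its sum is congruent to the $k$-th fundamental weight modulo the root lattice, with $k$ prime to $n$. Then, for some cyclic order, $(\mu_1,\mu_2,\mu_3-\omega)$ is realized for every cyclic interval $\omega$ of length $k$.*

*Proof.* By [KLM], the building of $PGL_n(\mathbb F_q((t)))$ contains a triangle with side lengths $\mu_i$. Extend the $i$-th side to a ray, and choose a chamber at infinity containing its end. Let $\phi_i$ be the map of the building which is translation by $\mu_i$ in every apartment containing that chamber.

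The composite $\phi=\phi_3\phi_2\phi_1$ is simplicial, fixes a point, and shifts the types of vertices by $k$. As $k$ is prime to $n$, it preserves an alcove. Its vertices $p_j$, $j\in\mathbb Z/n$, satisfy $\phi p_j=p_{j+k}$.

Take an apartment containing the third chamber at infinity and the alcove with vertices $q_j=\phi_2\phi_1p_j$. In this apartment $p_j-q_j=\mu_3-(p_{j+k}-p_j)$, and the vectors $p_{j+k}-p_j$ run through the cyclic intervals $\omega$ for some order. So $p_j,\phi_1p_j,q_j$ is a triangle of lattices with sides $\mu_1$, $\mu_2$, $\mu_3-\omega$. A nonzero Hall polynomial forces a nonzero Littlewood–Richardson coefficient [Ma, II.4]. ∎

*Proof of Proposition 5.1.* Grade $\mathfrak g$ by the cyclic group $Q/Q'$, giving $\sum\lambda_i$ degree $1$. Then $\mathfrak g_1$ is a tensor product of minuscule modules for the simple factors of $\mathfrak g_0$.

Take $g_1,g_2,g_3$ general in the subgroup with Lie algebra $\mathfrak g_0$, and put $\psi_1=\psi(g)$. By weight considerations, $\psi_1\in\mathfrak g_1$. As in Corollary 2.4, $\psi_1$ is computed by the three-point function of $\mathfrak g_0$, which is the product of those of its simple factors. So $\psi_1$ is a pure tensor. By Lemma 5.4 and Proposition 2.2, each of its tensor factors has nonzero coordinates at all the cyclic intervals of some order.

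Put $\psi_2=[K_a\psi_1,\psi_1]\in\mathfrak g_2$. For a root $\delta$ with $(a,\delta)=0$ we have

$$(D_a\psi)_\delta=(\lambda,\delta)\sum_{\{\gamma,\gamma'\}:\ \gamma+\gamma'=\delta}\frac{(a,\gamma)}{(\lambda,\gamma)(\lambda,\gamma')}\,[\psi_\gamma,\psi_{\gamma'}]. \tag{5.5}$$

By Lemma 5.3, if $\delta\notin\Gamma$, then this function vanishes on $\Psi$, and so do its derivatives along our vector fields. This gives two tests. A root $\delta$ of degree $2$ lies in $\Gamma$ if $(\psi_2)_\delta\ne0$ for some $a$. A root $\varepsilon$ of degree $3$ lies in $\Gamma$ if, for some $a$ and some $b\in\mathfrak t$ orthogonal to $\varepsilon$,

$$\sum_{\gamma+\delta=\varepsilon,\ \deg\gamma=1}\frac{(b,\gamma)}{(\lambda,\gamma)(\lambda,\delta)}\,[(\psi_1)_\gamma,(\psi_2)_\delta]\ne0. \tag{5.6}$$

Both sums will turn out to be Cauchy determinants. We write

$$\operatorname{Cau}(x_1,\dots,x_n;s_1,\dots,s_n)=\det\bigl(1/(x_i+s_j)\bigr).$$

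This is nonzero when the $x_i$ are distinct and the $s_j$ are distinct.

a) Here $\mathfrak g_1=U\otimes\Lambda^2V$, $\mathfrak g_2=\Lambda^2U\otimes\Lambda^4V$ and $\mathfrak g_3=\Lambda^3U\otimes V$, with $\dim U=\dim V=5$. Up to nonzero constants, the brackets are given by exterior multiplication and contraction.

Let $x_c$ and $y_j$ be the eigenvalues of $\lambda$ on $U$ and $V$. Each list consists of distinct numbers. We have $\psi_1=u\otimes p$, where all coordinates $u_c$ are nonzero. We may index the basis of $V$ by $\mathbb Z/5$ so that all $p_{j,j+1}$ are nonzero. Put $s_j=y_j+y_{j+1}$, so that $s_j\neq s_{j+1}$. Write $\hat\jmath$ for the complement of $j$.

Fix $j$. Let $a$ act by $0$ on $U$, and on $V$ by $0,\frac12,\frac12,-\frac12,-\frac12$ in the positions $j,j+1,\dots,j+4$. For $\delta=(c,c';\hat\jmath)$ only two pairs contribute to (5.5). Up to a universal constant,

$$\frac{(\psi_2)_\delta}{(\lambda,\delta)}=u_cu_{c'}\,p_{j+1,j+2}\,p_{j+3,j+4}\operatorname{Cau}(x_c,x_{c'};s_{j+1},s_{j+3}).$$

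Call $j$ *good* if $s_{j+1}\ne s_{j+3}$. For good $j$, all the roots $(c,c';\hat\jmath)$ lie in $\Gamma$.

No value occurs three times among the $s_j$, so at least three indices are good. Two of them, $j$ and $j+1$, are adjacent. The roots

$$(1;j,j+1),\qquad(2,3;\hat\jmath),\qquad(4,5;\widehat{j+1})$$

lie in $\Gamma$ and have sum zero. By (5.2), $3x$ is realized.

Next take $\varepsilon=(1,2,3;j+1)$, and keep the same $a$. The roots $\gamma$ occurring in (5.6) are $(c;j+1,j')$ with $c\le3$ and $j'\neq j+1$. We can choose $b$ orthogonal to $\varepsilon$ so that $(b,\gamma)$ is $1$ for $j'=j$ and $0$ otherwise. To do so, let $b$ have eigenvalue $-\frac15$ at the positions $1,2,3$ of $U$, eigenvalue $\frac35$ at the positions $j,j+1$ of $V$, and $-\frac25$ at the other positions of $V$. Then (5.6) is a nonzero multiple of the column expansion of

$$\operatorname{Cau}(x_1,x_2,x_3;s_j,s_{j+1},s_{j+3}).$$

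Put $k=j+3$. If the value $s_k$ occurs only once, then $\varepsilon\in\Gamma$. If also $s_{k-1}\neq s_{k+1}$, then $j+1$ is good, and $-\varepsilon=(4,5;\widehat{j+1})\in\Gamma$.

Such a $k$ exists. If two values are repeated, take the remaining index. If the only repetition is $s_l=s_{l+2}$, take $k=l+3$. If there is no repetition, any $k$ will do. By (5.2), $2x$ is realized.

b) Here

$$\mathfrak g_1=\mathbb C^6\otimes\mathbb C^3\otimes\mathbb C^2,\qquad \mathfrak g_2=\Lambda^2\mathbb C^6\otimes\Lambda^2\mathbb C^3,\qquad \mathfrak g_3=\Lambda^3\mathbb C^6\otimes\mathbb C^2,$$

and all coordinates of the pure tensor $\psi_1$ are nonzero. Let $x_i$, $y_p$ and $\pm w$ be the eigenvalues of $\lambda$ on the three factors. Let $a=\operatorname{diag}(1,-1)$ on $\mathbb C^2$; it is orthogonal to all roots of degree $2$.

Take $\varepsilon=(i,j,k;+)$. The roots $\gamma$ in (5.6) are $(i',p,+)$ with $i'\in\{i,j,k\}$. For each $p_0$ we can choose $b$ orthogonal to $\varepsilon$ so that $(b,\gamma)$ is $1$ for $p=p_0$ and $0$ otherwise. To do so, let $b$ have eigenvalue $-\frac16$ at $i,j,k$, eigenvalue $\delta_{pp_0}-\frac13$ at $p$, and $\frac12$ at $+$.

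Substituting (5.5) into (5.6), we get a nonzero multiple of $\sum_{n\ne p_0}C_n$, where

$$C_n=\operatorname{sgn}(p,q,n)\operatorname{Cau}(x_i,x_j,x_k;\ y_p+w,\ y_q+w,\ y_n-w),\qquad\{p,q,n\}=\{1,2,3\}.$$

If all three sums vanish, then $C_1=C_2=C_3=0$. But $C_n\neq0$ when $y_n$ is the smallest eigenvalue and $w>0$, or the largest and $w<0$. So $\varepsilon\in\Gamma$. The same argument applies with the sign $-$. Thus $\Gamma$ contains every root of degree $3$, and in particular a pair of opposite roots. By (5.2), $2x$ is realized. ∎

## 6. The Saturation Theorem

We can now assemble the results of the preceding sections.

**Theorem 6.1.** *Let $\mathfrak g$ be a simply laced semisimple Lie algebra. Let $\lambda_1,\lambda_2,\lambda_3$ be dominant weights whose sum lies in the root lattice, and suppose that one of them is regular. If (1.1) holds for some $N\ge1$, then it holds for every $N\ge2$.*

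*Proof.* We show, by induction on $|R|$, that a feasible admissible triple $x$ with $\lambda_3$ regular has the following properties:

a) $x$ is realized, if $R$ has only components of types $A$ and $D$;

b) $2x$ and $3x$ are realized.

The theorem follows from b) by adding triples. Statement a) is contained in [KT] and [OA], but it comes out of the same induction.

We may assume that $R$ is irreducible. If a conjugate of $x$ is admissible and feasible for a proper subsystem, we conclude by induction and Corollary 2.4. So we may assume that Lemma 3.1 applies. In types $A$ and $D$ all stabilizers then have order at most $2$, and Proposition 4.1 gives a).

Let $R$ be of type $E$, let $N\in\{2,3\}$, and suppose that $Nx$ is not realized. The stabilizers are cyclic of order at most $6$. By Proposition 5.1 none has order $5$, and if $N=2$ none has order $6$.

We claim that no stabilizer contains an element $s$ of order $N$. Suppose that one does. Then a conjugate of $Nx$ is admissible and feasible for $R_s$. By Corollary 2.4 it is not realized for $R_s$. In view of a), this leaves only $R=E_8$, with $R_s=E_7A_1$ and $N=2$, or with $R_s=E_6A_2$ and $N=3$.

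Consider the corresponding component of $X^s$. Its semistable points are stable. Their stabilizers are cyclic and contain $s$, so they have order $2$ or $4$ when $N=2$, and order $3$ or $6$ when $N=3$. Modulo $\langle s\rangle$ they therefore have order at most $2$.

Hence the factor $E_7$ or $E_6$ satisfies the hypothesis of Proposition 4.1 with $m=2$, and the conjugate of $Nx$ is realized for that factor. It is realized for the factor of type $A$ by a). This contradiction proves the claim.

So if $N=2$, every stabilizer has order dividing $3$, and if $N=3$, every stabilizer has order dividing $4$. In both cases Proposition 4.1, with $m=N+1$, shows that $Nx$ is realized. This is a contradiction. ∎

**Remark 6.2.** The argument does not reach $N=1$ for $E_8$. A curve of section 4 could give an interval such as $[\frac13,\frac23]$, which contains no integer, and we do not know how to exclude this.

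## References

[Am] F. Ambro, *Quasi-log varieties*, Proc. Steklov Inst. Math. 240 (2003).

[BK] M. Brion and S. Kumar, *Frobenius Splitting Methods in Geometry and Representation Theory*, Birkhäuser, 2005.

[Cu] C. W. Curtis, *A further refinement of the Bruhat decomposition*, Proc. Amer. Math. Soc. 102 (1988).

[DL] C. Dong and J. Lepowsky, *Generalized Vertex Algebras and Relative Vertex Operators*, Birkhäuser, 1993.

[DW] H. Derksen and J. Weyman, *Semi-invariants of quivers and saturation for Littlewood–Richardson coefficients*, J. Amer. Math. Soc. 13 (2000).

[FK] I. Frenkel and V. Kac, *Basic representations of affine Lie algebras and dual resonance models*, Invent. Math. 62 (1980).

[Ki] J. Kiers, *On the saturation conjecture for Spin(2n)*, Experimental Mathematics (2019).

[KKM] M. Kapovich, S. Kumar and J. Millson, *The eigencone and saturation for Spin(8)*, Pure Appl. Math. Q. 5 (2009).

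[KLM] M. Kapovich, B. Leeb and J. Millson, *The generalized triangle inequalities in symmetric spaces and buildings with applications to algebra*, Mem. Amer. Math. Soc. 192 (2008).

[KM1] M. Kapovich and J. Millson, *Structure of the tensor product semigroup*, Asian J. Math. 10 (2006).

[KM2] M. Kapovich and J. Millson, *A path model for geodesics in Euclidean buildings and its applications to representation theory*, Groups Geom. Dyn. 2 (2008).

[KS] S. Kumar and K. Schwede, *Richardson varieties have Kawamata log terminal singularities*, Int. Math. Res. Not. (2014).

[KT] A. Knutson and T. Tao, *The honeycomb model of $GL_n(\mathbb C)$ tensor products I: proof of the saturation conjecture*, J. Amer. Math. Soc. 12 (1999).

[Ma] I. G. Macdonald, *Symmetric Functions and Hall Polynomials*, second edition, Oxford, 1995.

[MF] A. S. Mishchenko and A. T. Fomenko, *Euler equations on finite-dimensional Lie groups*, Math. USSR Izv. 12 (1978).

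[MPR] P.-L. Montagard, B. Pasquier and N. Ressayre, *Two generalizations of the PRV conjecture*, Compositio Math. 147 (2011).

[Na] H. Nakajima, *Quiver varieties and Kac–Moody algebras*, Duke Math. J. 91 (1998).

[OA] OpenAI, *Tensor saturation for even spin groups*, preprint, September 2026, github.com/openai/math.

[Sa] Y. Saito, *Crystal bases and quiver varieties*, Math. Ann. 324 (2002).

[ST] A. Savage and P. Tingley, *Quiver Grassmannians, quiver varieties and the preprojective algebra*, Pacific J. Math. 251 (2011).

[Te] C. Teleman, *The quantization conjecture revisited*, Ann. of Math. 152 (2000).

[Vi] E. B. Vinberg, *The Weyl group of a graded Lie algebra*, Math. USSR Izv. 10 (1976).
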